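\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\XOR}{\mathrm{XOR}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\XM}{\textup{XOR-MAJ}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\rank}{\operatorname{rank}}

\title{Easy Instances on Lossless Expanders:\\ Goldreich's Function and Noisy XOR at Constant Locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goldreich's function applies a fixed predicate to small subsets of a secret string, and these subsets are the edges of a hypergraph. It has been conjectured that, with the standard predicate XOR-MAJ, the function is one-way and pseudorandom on \emph{every} sufficiently good expander.

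We refute this conjecture for every sufficiently large constant locality. Starting from any hypergraph on $n$ vertices, of suitable polynomial size, in which sets of up to $n^{0.99}$ edges expand, we add $o(n)$ edges that nearly preserve the expansion and make the output distinguishable from random. With $n^2$ new edges the function can be inverted. We also show that for every noise rate below $1/2$, noisy $k$-XOR is easy on some lossless expanders with constant $k$ and polynomially many equations. The previous counterexample had polylogarithmic $k$ and quasi-polynomially many equations.

Our approach resembles the worst-case to expander-case reductions of Abboud and Wallheimer: attach a random expansion layer, and control its effect with small gadgets. Our layer is made of independent random lines or hyperplanes over a finite field.
\end{abstract}

\section{Introduction}

Expansion is the standard evidence that a sparse system of constraints is hard to solve. A prominent example is Goldreich's candidate one-way function~\cite{Gol00}. It is specified by a predicate $P:\{0,1\}^d\to\{0,1\}$ and a hypergraph $G$ on $[n]$, whose edges $e_1,\ldots,e_m$ are ordered $d$-tuples of distinct vertices. On a seed $s\in\{0,1\}^n$ it outputs
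\[
f_{G,P}(s)=\big(P(s_{e_1}),\ldots,P(s_{e_m})\big).
\]
The most important regime has constant \emph{locality} $d$ and polynomial $m$. There the function is the leading candidate for a pseudorandom generator of polynomial stretch in $\mathrm{NC}^0$, a primitive used for secure computation with constant overhead~\cite{IKOS08} and for obfuscation~\cite{JLS21}. The hypergraph is required to expand in the following sense.

\begin{definition}[Expander]
A hypergraph with edges of size $d$ is an \emph{$(r,\alpha)$-expander} if every set $S$ of at most $r$ edges covers at least $\alpha d|S|$ vertices.
\end{definition}

When $\alpha$ is close to $1$ the expander is called \emph{lossless}. The standard predicate, proposed by Applebaum and Lovett~\cite{AL18} to withstand linear and algebraic attacks, is
\[
\XM_d(z)=z_1\oplus\cdots\oplus z_{\lfloor d/2\rfloor}\oplus\MAJ(z_{\lfloor d/2\rfloor+1},\ldots,z_d).
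\]
Applebaum and Raykov~\cite{AR16} turned Goldreich's proposal into a concrete assumption. In our notation, it says that $f_{G,\XM_d}$ is hard to invert on \emph{every} $(n^{0.99},0.9)$-expander with at most $n^{\delta d}$ edges, for a universal constant $\delta>0$. A stronger form asserts pseudorandomness. Assumptions that range over all expanders are valuable because they allow the hypergraph to come from a succinct description, or from a sampler with negligible error~\cite{AR16,AK19}.

\begin{question}\label{q:goldreich}
Is Goldreich's function with $\XM$ and constant locality hard on every lossless expander?
\end{question}

The same belief has been held about \emph{noisy $k$-XOR}, also called sparse LPN. Here the predicate is the parity $\XOR_k$ of $k$ bits, each output is flipped independently with probability $\eta$, and the task is to tell the result from a uniform string. Hardness assumptions based on expansion go back to Alekhnovich~\cite{Ale03}. Recently, B{\l}asiok, Lou, Rosen and Sudan~\cite{BLRS26} found expanders on which the problem is easy. Their examples have polylogarithmic $k$ and quasi-polynomially many edges, which leaves the classical regime open.

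\begin{question}\label{q:xor}
Is noisy $k$-XOR with constant $k$, constant noise and polynomially many equations hard on every lossless expander?
\end{question}

We answer both questions negatively.

\subsection{Our Contribution: Leaking Reductions}

Abboud and Wallheimer~\cite{AW23} showed that expansion can often be supplied separately from the structure that determines the answer to a problem. They attach a random \emph{expansion layer} to a given graph, prove expansion by a union bound, and use small gadgets to make the effect of the layer on the answer predictable. Their conclusion is that expanders can be as hard as any instance. We adopt their reduction framing, with a layer that resembles theirs, to show that expanders can be easy. Our layer is random enough for the union bound, and its predictable effect is to reveal chosen bits of the seed.

Throughout, $\gamma,\eps\in(0,1)$ are arbitrary constants, $r=n^{1-\gamma}$, and $d$ is a constant.

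\begin{definition}[Leaking reduction]\label{def:leak}
A \emph{leaking reduction with blowup $B(n)$} for a $d$-ary predicate, possibly with noise, is a randomized polynomial-time algorithm of the following kind. Its input is an $(r,\alpha)$-expander $H$ on $[n]$ with at most $n^{\eps\gamma d/4}$ edges, and a set $U\subseteq[n]$. It appends at most $|U|\cdot B(n)$ edges to $H$, and outputs the resulting hypergraph $G$ together with a circuit. With probability $1-o(1)$:
\begin{enumerate}[label=(\arabic*)]
\item $G$ is an $(r,\alpha-\eps)$-expander.
\item The circuit reads the output bits of the new edges and prints $O(\log n)$ strings. With probability $1-o(1)$ over a uniform seed $s$ and the noise, one of them is $s_U$.
\end{enumerate}
\end{definition}

Leaking $O(\log n)$ bits is enough to distinguish the output from random, and leaking all bits is enough to invert (Section~\ref{sec:attacks}). We make two remarks about scope.

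\begin{itemize}
\item Our attacks are polynomial-size circuits that depend on $G$. This is the usual model for assumptions about every fixed expander. The circuit is produced efficiently along with $G$.
\item The results say nothing against uniformly random hypergraphs. They need $d$ to be a large constant, and they give expansion up to size $n^{1-\gamma}$, not up to linear size. It remains open whether some other predicate is secure on every expander.
\end{itemize}

\subsection{Applications}

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|l|}
\hline
Problem & Locality & Edges & Noise & Source\\ \hline
Noisy XOR & $(\log n)^{O(1)}$ & $2^{O(\log^2 n)}$ & $1/3$ & \cite{BLRS26}\\
Noisy XOR & $(\log n)^{O(1)}$ & $n^{O(1)}$ & $n^{-\Omega(1)}$ & \cite{BLRS26}, conditional\\ \hline
Noisy XOR & $k=O(1)$ & $n^{O(1)}$ & any $\eta<1/2$ & Theorem~\ref{thm:xor}\\
Noisy XOR & $k=O(1)$ & $n+o(n)$ & $k^{-O(1)}$ & Theorem~\ref{thm:xor}\\
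XOR-MAJ, distinguishing & $O(1)$ & $n$ or more & none & Corollary~\ref{cor:main}\\
XOR-MAJ, inverting & $O(1)$ & $n^2$ or more & none & Corollary~\ref{cor:main}\\
XOR $\oplus$ monotone, inverting & $O(1)$ & $n^{O(1)}$ & none & Theorem~\ref{thm:monotone}\\ \hline
\end{tabular}
\caption{Easy instances in which sets of up to $n^{1-\gamma}$ edges expand losslessly. The hypergraphs of~\cite{BLRS26} are explicit, whereas ours are sampled.}
\end{table}

\paragraph{XOR-MAJ}
Our main result is a leaking reduction with sublinear blowup.

\begin{theorem}[Leaking reduction for XOR-MAJ]\label{thm:maj}
For every $d\ge d_0(\gamma,\eps)$, the predicate $\XM_d$ has a leaking reduction with blowup $n^{1-\gamma/3}$.
\end{theorem}

Applied to a random hypergraph, it answers Question~\ref{q:goldreich} and refutes the assumption above for every $\delta>0$.

\begin{corollary}\label{cor:main}
Let $d$ be a sufficiently large constant and let $n\le m\le n^{d/10^4}$. For all large $n$ there is an $(n^{0.99},0.9)$-expander $G$ with $m$ edges such that a polynomial-size circuit distinguishes the output of $f_{G,\XM_d}$ from uniform with advantage $1-o(1)$. If $m\ge n^2$, there is such an expander for which a polynomial-size circuit inverts $f_{G,\XM_d}$ with probability $1-o(1)$.
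\end{corollary}

\paragraph{Noisy $k$-XOR}
The next theorem answers Question~\ref{q:xor} for every noise rate. The exponent of the blowup does not depend on $k$, so the number of equations is far below the threshold $n^{k/2}$ at which random instances are known to become easy.

\begin{theorem}[Leaking reductions for noisy XOR]\label{thm:xor}
For every $\eta<1/2$ there is $C=C(\eta)$ such that, for every $k\ge k_0(\gamma,\eps,\eta)$, the predicate $\XOR_k$ with noise rate $\eta$ has a leaking reduction with blowup $n^C$. For $k\ge k_0(\gamma,\eps)$ and noise rate at most $k^{-2\lceil 10/\gamma\rceil}$, it has one with blowup $n^{1-\gamma/3}$.
\end{theorem}

\paragraph{Other predicates}
Replacing the majority by another monotone function does not rescue the assumption.

\begin{theorem}[Leaking reduction for XOR $\oplus$ monotone]\label{thm:monotone}
There is an absolute constant $C$ with the following property. For all $d\ge d_0(\gamma,\eps)$, all $k\ge d/3$ and every monotone function $Q$ on $d-k$ bits, the predicate $z_1\oplus\cdots\oplus z_k\oplus Q(z_{k+1},\ldots,z_d)$ has a leaking reduction with blowup $n^C$.
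\end{theorem}

\subsection{Related Work}

Expansion provably defeats many restricted algorithms, including linear tests, algebraic refutations and the sum-of-squares hierarchy~\cite{AL18,KMOW17}. Oliveira, Santhanam and Tell~\cite{OST19} showed that an expander whose neighbor function has low complexity can make Goldreich's generator insecure. Their results concern long stretch and growing locality, and some depend on the existence of suitable expanders.

The closest work is~\cite{BLRS26}. It interprets noisy XOR on the expanders of Guruswami, Umans and Vadhan~\cite{GUV09} as a Reed--Muller decoding problem. The idea of placing the outputs of an expander inside a low-degree code comes from these two papers. The difference here is that the neighbors of an edge are not computed by a few algebraic maps. Each variable receives its own independent random flat, and this extra randomness is what permits constant locality.

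Our decoder is an instance of the error-locating method of Berlekamp and Welch, in the abstract form of Pellikaan~\cite{Pel92}. For high noise we follow Saptharishi, Shpilka and Volk~\cite{SSV17}, who reduce random errors in Reed--Muller codes to erasures, and Kudekar et al.~\cite{KKMPSU17}, who handle erasures by a sharp threshold. We prove the versions that we need. Sparse random families of lines were used earlier, for low-degree testing, by Goldreich and Sudan~\cite{GS06}.

\section{Preliminaries}

We use ``vertex'' and ``variable'' interchangeably. Unless stated otherwise, asymptotic notation refers to $n\to\infty$ with all constants fixed. Let $q$ be a power of two, so that $\F_2\subseteq\F_q$, and let $\Omega=\F_q^c$. A \emph{flat} is an affine subspace $F\subseteq\Omega$, and $1_F$ is its indicator function. A uniformly random flat of codimension $j$ contains a given point with probability $q^{-j}$. It contains two given distinct points with probability
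\begin{equation}\label{eq:pair}
\frac{q^{c-j}(q^{c-j}-1)}{q^c(q^c-1)}\le q^{-2j}.
\end{equation}
Let $\RM(a)$ be the space of functions $\Omega\to\F_q$ given by polynomials of total degree at most $a$.

\begin{fact}[Reed--Muller codes, see~\cite{DGM70}]\label{fact:rm}
The monomials of total degree at most $a$ with all exponents below $q$ form a basis of $\RM(a)$. For $a<q$, a nonzero member of $\RM(a)$ vanishes on at most an $a/q$ fraction of $\Omega$. For $0\le a<c(q-1)$, we have $\RM(a)^\perp=\RM(c(q-1)-a-1)$.
\end{fact}

Given a space $W$ of functions on $\Omega$, we identify a point $x$ with the functional $h\mapsto h(x)$ on $W$. This defines $\rank(T)$ for $T\subseteq\Omega$. We say that $T$ \emph{spans} $x$ if every $h\in W$ that vanishes on $T$ also vanishes at $x$.

\begin{fact}\label{fact:span}
For every $T\subseteq\Omega$, at most $\dim W$ points $x\in T$ are not spanned by $T\setminus\{x\}$.
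\end{fact}

Indeed, these points are linearly independent. Besides the Chernoff and Hoeffding bounds, we use two results on Boolean functions. Neither is needed for Theorem~\ref{thm:maj}. Write $T_p$ for a random subset that contains each element of a ground set independently with probability $p$.

\begin{fact}[Friedgut and Kalai~\cite{FK96}]\label{fact:fk}
There is an absolute constant $K$ with the following property. Let $\mathcal A$ be an increasing family of subsets of an $M$-element set that is invariant under a transitive permutation group, and let $0<\delta<1/2$. If $\p[T_p\in\mathcal A]>\delta$, then $\p[T_{p'}\in\mathcal A]>1-\delta$ whenever $p+K\log(1/(2\delta))/\log M\le p'\le 1$.
\end{fact}

\begin{fact}[Kahn, Kalai and Linial~\cite{KKL88}]\label{fact:kkl}
There is an absolute constant $c_0>0$ such that every nonconstant Boolean function on at most $d$ bits, with mean $\mu$, has a variable of influence at least $c_0\mu(1-\mu)(\log d)/d$. The influence of a variable is the probability that flipping it changes the value on a uniform input.
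\end{fact}

\section{Technical Overview}

Consider noisy XOR first. A layer of independent random edges expands, but we have no way to decode it. For a decodable layer, let the equations be the points of $\F_q^c$ and let the variables be lines. The equation at a point is the sum of the variables on the lines through it. The noiseless output is then a function $z=\sum_F s_F1_F$.

Suppose that each point lies on about $k$ lines, so that there are about $kq^{c-1}$ lines. Let $g$ be a polynomial of degree $a\approx q/(40k)$. Its restriction to a line has only $a+1$ degrees of freedom. Hence $gz$ lies in a known space of dimension about $q^c/40$, whatever the seed is. On the other hand, $g$ has $\Omega(q^c)$ coefficients when $c$ and $k$ are constant, so it can be chosen to vanish on a constant fraction of corrupted points. These two facts let us remove the noise by solving a linear system.

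It remains to choose the lines. The natural choice is to take all lines in $k$ fixed directions. This fails to expand, since the $2^k$ corners of a box with these directions meet each of their lines twice. We instead choose every line independently. The dimension count did not use any relation between the lines, so it is unaffected. Expansion now follows from a union bound. In a set that fails to expand, a small sample of the shared lines pins down two points on most of the others, and this is too unlikely.

Three small gadgets control the remaining effects of the layer. \emph{Padding} variables bring all equations to the same length. A \emph{target point} has all but one of its lines assigned to variables whose values we can guess, so decoding at this point reveals one chosen bit. Finally, \emph{anchor} variables occupy a small fraction of the majority inputs in all the edges. If the anchors are all ones, the majority equals $1$ except with probability $e^{-\Omega(d)}$. This is far below the noise rate $d^{-O(1)}$ that lines can tolerate. To reach noise close to $1/2$, we replace lines by hyperplanes.

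\section{The Reductions}

All our reductions use one construction. Each new edge has $k\ge d/3$ \emph{parity positions}, $w\le\eps d/4$ \emph{anchor positions} and $d-k-w\ge0$ \emph{free positions}. For noisy XOR, $k=d$ and $w=0$.

\subsection{The Expansion Layer Construction}

There are two versions. Each specifies a dimension $c$, a codimension $j$, a size bound $\Lambda$ and a tolerated noise rate $\eta_0$.
\begin{itemize}
\item \textbf{Lines.} Let $c=\lceil10/\gamma\rceil$, $j=c-1$, $\Lambda=q^{c-5}$ and $\eta_0=k^{-2c}$.
\item \textbf{Hyperplanes.} Let $\eta_0<1/2$ be any given constant, and put $\sigma=(1/2-\eta_0)/4$. Choose an odd $c\ge3$ such that the sum of $c$ independent uniform variables on $[0,1]$ is at most $(c+1)/2$ with probability less than $1/2+\sigma$. This is possible by the central limit theorem. Let $j=1$ and $\Lambda=q^{1/(24c)}$.
\end{itemize}
We assume that $d$ is large in terms of $\gamma$, $\eps$, $c$ and, for hyperplanes, $\sigma$. Let $q$ be the least power of two with $\Lambda\ge kr$. Then $q\to\infty$, and
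\begin{equation}\label{eq:size}
q^c=O\big(r^{c/(c-5)}\big)=O\big(n^{1-\gamma/2}\big)\ \text{ for lines},\qquad
q^c=O\big(n^{24c^2}\big)\ \text{ for hyperplanes}.
\end{equation}

\paragraph{The flats.}
Let $\kappa=\lceil k^{2/3}\rceil$ and $N=(k-\kappa)q^j$. Sample independent uniform flats $F_1,\ldots,F_N$ of codimension $j$. Flats are always counted by their indices. Let $\deg(x)$ be the number of flats through $x$, and call $x$ \emph{regular} if $k-2\kappa\le\deg(x)\le k$.

The degree has mean $k-\kappa$ and variance at most $k$. By Chebyshev's inequality, a point is irregular with probability at most $k^{-1/3}$. Hence, with probability at least $1/2$, at most a $2k^{-1/3}$ fraction of the points are irregular. We resample until this holds, giving up after $n$ attempts. All gadgets use the same flats.

\paragraph{The variables.}
Reserve a set $D=\{u_1,\ldots,u_k,u'_1,\ldots,u'_k\}$ of $2k$ variables. Outside $D$, reserve $\lceil\log n\rceil$ disjoint \emph{anchor tuples} of $w$ variables each. Split the remaining variables into two sets $V_1,V_2$, each of size at least $n/3$.

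\paragraph{The gadgets.}
A gadget for an anchor tuple $A$ and a variable $v\notin D\cup A$ is built as follows, with all choices independent.
\begin{enumerate}[label=(\arabic*)]
\item For each $i\in[N]$, draw $\varphi(i)$ uniformly from $V_1\setminus\{v\}$. Let $X$ be the set of regular points $x$ such that $\varphi$ is injective on the flats through $x$.
\item For each $x\in\Omega$, draw a uniform tuple $\omega_x$ of $d-k-w$ distinct variables from $V_2\setminus\{v\}$.
\item Draw a uniform \emph{target point} $x_0\in\Omega$. If it is irregular, the gadget has no edges. Otherwise, let $\psi$ agree with $\varphi$ on the flats that miss $x_0$, and send the flats through $x_0$ bijectively to $v,u'_1,\ldots,u'_{\deg(x_0)-1}$.
\item For each $x\in X\setminus\{x_0\}$, add one edge. Its parity positions hold the variables $\psi(i)$ with $x\in F_i$, followed by the padding $u_1,\ldots,u_{k-\deg(x)}$. Its anchor positions hold $A$, and its free positions hold $\omega_x$.
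\end{enumerate}
Each edge consists of $d$ distinct variables. To obtain $G$, append to $H$ the edges of $R=\lceil\log^2n\rceil$ independent gadgets for every anchor tuple $A$ and every $v\in U\setminus(D\cup A)$. The blowup is $O(q^c\log^3n)$. By~\eqref{eq:size}, for large $n$ it is at most $n^{1-\gamma/3}$ for lines and at most $n^{24c^2+1}$ for hyperplanes.

The next two theorems state the properties of the layer.

\begin{theorem}\label{thm:expansion}
If $H$ is an $(r,\alpha)$-expander with at most $n^{\eps\gamma d/4}$ edges, then $G$ is an $(r,\alpha-\eps)$-expander with probability $1-o(1)$.
\end{theorem}

\begin{theorem}\label{thm:decode}
Fix the flats and a seed $s$, and consider a gadget for the variable $v$. Let $(\nu_x)_{x\in\Omega}$ be i.i.d.\ bits of mean at most $\eta_0$, independent of $(\varphi,x_0)$. Suppose that we are given the description of the gadget, the values $s_D$, and for the edge of each point $x$ the bit
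\[
\nu_x\oplus(\text{the parity of $s$ on the parity positions of the edge}).
\]
Then a deterministic polynomial-time algorithm outputs $s_v$ with probability at least $3/4$ over $\varphi$, $x_0$ and $\nu$.
\end{theorem}

\subsection{The Layer Expands}

We first show that a small set of points shares few flats. Call a flat \emph{shared} in $S\subseteq\Omega$ if it contains at least two points of $S$.

\begin{lemma}\label{lem:flats}
With probability $1-o(1)$, every nonempty set $S$ of at most $r$ regular points contains a point that lies on fewer than $64c$ flats shared in $S$.
\end{lemma}

\begin{proof}
Resampling conditions on an event of probability at least $1/2$, so it suffices to prove the lemma for independent flats. For $J\subseteq[N]$, let $Z(J)$ be the set of points that lie on at least $4c$ flats of $J$. This set depends only on the flats in $J$.

Define $\zeta(L)=Lq$ for lines and $\zeta(L)=L^{4c}$ for hyperplanes. We claim that with probability $1-o(1)$,
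\begin{equation}\label{eq:Z}
|Z(J)|\le\zeta(|J|)\qquad\text{for all }J\subseteq[N].
\end{equation}
For lines this always holds. For hyperplanes, by~\eqref{eq:pair}, the probability that some two points lie on $4c$ common flats is at most $q^{2c}(Nq^{-2})^{4c}\le k^{4c}q^{-2c}=o(1)$. If there are no such points, then any $4c$ flats have at most one common point, which gives~\eqref{eq:Z}.

Suppose that~\eqref{eq:Z} holds and that $S$ violates the lemma. Let $I$ be the set of flats shared in $S$, and let $L=|I|$. Then $1\le L\le k|S|\le\Lambda$, and each point of $S$ lies on at least $64c$ flats of $I$. Fix two points of $S$ on each flat of $I$.

Choose $J\subseteq I$ by keeping each index independently with probability $1/8$. A point of $S$ lies on at least $8c$ flats of $J$ in expectation. By the Chernoff bound, it is outside $Z(J)$ with probability at most $e^{-c}\le1/16$. So with probability at least $1-1/8-2/16=3/4$, a given flat of $I$ is outside $J$ and has both of its fixed points in $Z(J)$. Consequently there are disjoint sets $J,I'\subseteq I$ such that
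\begin{equation}\label{eq:witness}
|I'|\ge 3L/4,\qquad |Z(J)|\le\zeta(L),\qquad |F_i\cap Z(J)|\ge2\ \text{ for all }i\in I'.
\end{equation}

We bound the probability that such a triple $(I,J,I')$ exists. For a given $L$ there are at most $\binom NL3^L\le(3eN/L)^L$ triples of index sets. Fix one and expose the flats in $J$. If $|Z(J)|\le\zeta(L)$, then by~\eqref{eq:pair} each flat of $I'$ independently contains two points of $Z(J)$ with probability at most $\theta^2$, where $\theta=\zeta(L)q^{-j}$. Provided that $\theta\le1$, the probability that some triple with $|I|=L$ satisfies~\eqref{eq:witness} is therefore at most
\[
\left(\frac{3eN}{L}\,\theta^{3/2}\right)^L .
\]
For lines, $\theta=Lq^{2-c}\le q^{-3}$ and $N/L\le kq/\theta$, so the base of this power is at most $3ekq^{-1/2}$. For hyperplanes, $\theta\le q^{-5/6}$ and $N\le kq$, so the base is at most $3ekq^{-1/4}$. In both cases the sum over $L\ge1$ is $o(1)$.
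\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Fix flats that satisfy Lemma~\ref{lem:flats}. Repeatedly removing the point given by the lemma shows that any $t\le r$ regular points meet at least $t(k-2\kappa-64c)$ flats. The lemma also shows that two regular points lie on fewer than $64c$ common flats.

Fix all target points. In each gadget whose target is regular, form the tuple of step (4) for \emph{every} regular $x\ne x_0$, even if $x\notin X$. Call these tuples and the edges of $H$ \emph{candidates}. Every edge of $G$ is a candidate, and the set that indexes the candidates does not depend on the maps $\varphi$ or the tuples $\omega_x$. By~\eqref{eq:size}, and since $d$ is large, there are at most $2n^{\eps\gamma d/4}$ candidates.

Consider a set $S$ of $t\le r$ candidates, of which $t_H$ belong to $H$. The \emph{draws} of $S$ are the following random variables, taken over all gadgets: the entries of $\omega_x$ for the points $x$ that $S$ uses in the gadget, and the values $\varphi(i)$ for the flats that meet these points and miss $x_0$. The value of every draw is a vertex covered by $S$. A gadget in which $S$ uses $t'$ points contributes at least
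\[
t'(k-2\kappa-128c)+t'(d-k-w)\ge(1-\eps/2)dt'
\]
draws, because $w\le\eps d/4$ and $d$ is large. It contributes at most $dt'$ draws.

Expose the draws one at a time. Call a draw a \emph{repeat} if its value equals an earlier draw or lies in one of the $t_H$ edges from $H$. Given the past, each draw is uniform on at least $n/4$ vertices, so it is a repeat with probability at most $4dt/n\le4dn^{-\gamma}$. Hence the probability that some set $S$ of at most $r$ candidates has at least $\eps d|S|/2$ repeats is at most
\begin{equation}\label{eq:repeats}
\sum_{t\ge1}\Big(2n^{\eps\gamma d/4}\cdot2^d\cdot(4dn^{-\gamma})^{\eps d/2}\Big)^t=o(1).
\end{equation}
Outside this event, every such $S$ covers at least
\[
\alpha dt_H+(1-\eps/2)d(t-t_H)-\eps dt/2\ge(\alpha-\eps)dt
\]
vertices, where we used $\alpha\le1$.
\end{proof}

\subsection{The Layer Leaks}

We now prove Theorem~\ref{thm:decode}. Suppose that $x_0$ is regular, and define $z:\Omega\to\F_2\subseteq\F_q$ by
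\[
z=\sum_{i=1}^N s_{\psi(i)}1_{F_i}.
\]
Since we know $s_D$, we can subtract the padding and obtain $y_x=z(x)+\nu_x$ for every $x\in X\setminus\{x_0\}$. Also, $z(x_0)$ is $s_v$ plus known bits. So it suffices to find $z(x_0)$.

The algorithm uses two spaces $E,W$ of functions $\Omega\to\F_q$ such that $g1_{F_i}\in W$ for all $g\in E$ and all $i$. In particular, $gz\in W$ for all $g\in E$.
\begin{itemize}
\item For lines, let $a=\lfloor q/(40k)\rfloor$ and $E=\RM(a)$, and let $W$ be the span of all the functions $g1_{F_i}$.
\item For hyperplanes, let $a=(c-1)(q-1)/2$, $E=\RM(a)$ and $W=\RM(a+q-1)$. The required inclusion holds because the hyperplane $\{\ell=0\}$ has indicator $1-\ell^{q-1}$.
\end{itemize}
The algorithm solves the following linear system in the unknowns $g\in E$ and $h\in W$, and takes $h(x_0)$ as its value for $z(x_0)$:
\begin{equation}\label{eq:system}
g(x_0)=1,\qquad h(x)=g(x)y_x\quad\text{for all }x\in X\setminus\{x_0\}.
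\end{equation}
This takes time polynomial in $q^c$. If the gadget has no edges, or the system yields no bit, the algorithm outputs $0$. Let $T=\{x\in\Omega:\nu_x=0\}$ be the set of clean points. Below, spans and ranks refer to $W$.

\begin{claim}\label{claim:system}
Suppose that $x_0\in X$ and that
\begin{enumerate}[label=(\alph*)]
\item some $g_0\in E$ with $g_0(x_0)\neq0$ vanishes on $X\setminus(T\cup\{x_0\})$, and
\item the set $(T\cap X)\setminus\{x_0\}$ spans $x_0$.
\end{enumerate}
Then~\eqref{eq:system} has a solution, and every solution has $h(x_0)=z(x_0)$.
\end{claim}

\begin{proof}
After scaling $g_0$, the pair $(g_0,g_0z)$ is a solution. For any solution $(g,h)$, the function $h-gz$ belongs to $W$ and vanishes on $(T\cap X)\setminus\{x_0\}$. By (b) it vanishes at $x_0$.
\end{proof}

Let $\xi=|\Omega\setminus X|/q^c$. A regular point is outside $X$ with probability $O(k^2/n)$, so
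\begin{equation}\label{eq:xi}
\E[\xi]\le2k^{-1/3}+o(1).
\end{equation}
Note that $X$, $T$ and $x_0$ are independent. The next two lemmas complete the proof of Theorem~\ref{thm:decode}.

\begin{lemma}
For lines, the hypotheses of Claim~\ref{claim:system} hold with probability at least $3/4$.
\end{lemma}

\begin{proof}
The restrictions of $E$ to a line form a space of dimension at most $a+1$. Therefore
\[
\dim W\le N(a+1)\le\Big(\frac1{40}+\frac kq\Big)q^c,
\qquad
\dim E=\binom{a+c}{c}\ge\Big(\frac{q}{40kc}\Big)^c .
\]
The expected size of $\Omega\setminus T$ is at most $k^{-2c}q^c$. By Markov's inequality, $|\Omega\setminus T|<\dim E$ except with probability $(40c/k)^c\le1/10$.

Fix such a $T$, and fix $X$. There is a nonzero $g_0\in E$ that vanishes on $\Omega\setminus T$. By Fact~\ref{fact:rm}, $g_0(x_0)=0$ with probability at most $a/q\le1/40$. If $x_0\in X$ and $g_0(x_0)\ne0$, then (a) holds and $x_0\in T\cap X$. By Fact~\ref{fact:span}, (b) fails for at most $\dim W$ points of $T\cap X$. The total failure probability is thus at most
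\[
\frac1{10}+\E[\xi]+\frac1{40}+\Big(\frac1{40}+\frac kq\Big),
\]
which is below $1/4$ by~\eqref{eq:xi}.
\end{proof}

\begin{lemma}
For hyperplanes, the hypotheses of Claim~\ref{claim:system} hold with probability at least $3/4$.
\end{lemma}

\begin{proof}
Here (b) implies (a). Indeed, the linear dependence in (b) is a function $g_0\in W^\perp$ that is supported on $(T\cap X)\cup\{x_0\}$ and is nonzero at $x_0$. By Fact~\ref{fact:rm}, $W^\perp=\RM(a-1)\subseteq E$. So we only have to consider (b).

The space $W$ has degree $(c+1)(q-1)/2$. Counting monomials, $\dim W/q^c$ tends to the probability that appears in the choice of $c$. Hence $\dim W\le(1/2+\sigma)q^c$ for large $q$. Put $p_i=1/2+i\sigma$, so that $T$ is distributed as $T_p$ for some $p\ge1-\eta_0=p_4$.

We first ignore $X$. Let $\beta(p)$ be the probability that $T_p\setminus\{x\}$ does not span $x$. Since $W$ is invariant under invertible affine maps, $\beta(p)$ does not depend on $x$. Taking expectations in Fact~\ref{fact:span} gives $p\,q^c\beta(p)\le\dim W$, so $1-\beta(p_2)\ge\sigma/p_2\ge\sigma$. Spanning $x$ is an increasing property of subsets of $\Omega\setminus\{x\}$. It is invariant under the invertible affine maps that fix $x$, and these act transitively on $\Omega\setminus\{x\}$. Applying Fact~\ref{fact:fk} with arbitrarily small constant $\delta$ gives $\beta(p_3)=o(1)$. Adding to a set all the points that it does not span gives a set of rank $\dim W$. Therefore
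\[
\E[\rank(T_{p_3})]\ge\dim W-\beta(p_3)q^c=\dim W-o(q^c).
\]

Now fix $X$ and let $\rho(p)=\E[\rank(T_p\cap X)]$. Then $\rho(p_3)\ge\dim W-(\xi+o(1))q^c$ and $\rho(p_4)\le\dim W$. Differentiating with respect to the inclusion probability of each point gives
\[
\rho'(p)=\sum_{x\in X}\p\big[(T_p\cap X)\setminus\{x\}\text{ does not span }x\big].
\]
This is nonincreasing in $p$. For $p\ge p_4$ we obtain
\[
\rho'(p)\le\frac{\rho(p_4)-\rho(p_3)}{\sigma}\le\frac{\xi+o(1)}{\sigma}\,q^c .
\]
The probability that $x_0\in X$ and (b) fails is exactly $\rho'(p)/q^c$. Averaging over $X$, the total failure probability is at most $(1+1/\sigma)\E[\xi]+o(1)$. By~\eqref{eq:xi}, this is below $1/4$ when $k$ is large.
\end{proof}

\subsection{Leaking Reductions for Noisy XOR}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
Take $d=k$ and $w=0$. Use hyperplanes with $\eta_0=\eta$ for the first statement, and lines for the second. The blowup was computed above, and expansion is Theorem~\ref{thm:expansion}.

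The circuit tries all $2^{2k}$ values for $s_D$. For each of them, and for each $v\in U\setminus D$, it decodes $R$ gadgets of $v$ and takes the majority. This gives one candidate for $s_U$.

Fix the flats and $s$, and consider the correct guess. The $R$ answers for $v$ are independent, and each is correct with probability at least $3/4$ by Theorem~\ref{thm:decode}. (For points that carry no edge, we draw the noise bits only for the analysis.) By Hoeffding's bound, the candidate is wrong with probability at most $\delta_n=ne^{-R/8}=o(1)$. By Markov's inequality, with probability at least $1-\sqrt{\delta_n}$ over the construction, the circuit fails with probability at most $\sqrt{\delta_n}$ over the seed and the noise.
\end{proof}

\subsection{Leaking Reductions for XOR-MAJ and Monotone Predicates}

Say that a Boolean function $Q$ is \emph{$(w,\delta)$-biasable} if some $w$ of its inputs can be fixed so that, when the other inputs are uniform, $Q$ takes some value $b$ with probability at least $1-\delta$.

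\begin{lemma}\label{lem:bias}
Let $P(z)=z_1\oplus\cdots\oplus z_k\oplus Q(z_{k+1},\ldots,z_d)$ with $k\ge d/3$. For either version of the layer, if $Q$ is $(w,\eta_0/2)$-biasable for some $w\le\eps d/4$, then that version is a leaking reduction for $P$.
\end{lemma}

\begin{proof}
Let the anchor positions be the $w$ fixed inputs of $Q$, and let $\tau$ be the values to which they are fixed. Expansion is again Theorem~\ref{thm:expansion}.

Call a seed \emph{good} if $s_A=\tau$ for some anchor tuple $A$, and the fraction of ones in $s_{V_2}$ is within $n^{-1/3}$ of $1/2$. The first condition fails with probability $(1-2^{-w})^{\lceil\log n\rceil}=o(1)$. The second fails with probability $o(1)$ by Hoeffding's bound.

Fix a good seed and a tuple $A$ with $s_A=\tau$. In a gadget for $A$, define
\[
\nu_x=Q(\tau,s_{\omega_x})\oplus b .
\]
These bits are i.i.d.\ and independent of $(\varphi,x_0)$. The string $s_{\omega_x}$ has constant length and is within statistical distance $o(1)$ of uniform. Hence $\E[\nu_x]\le\eta_0/2+o(1)\le\eta_0$. After adding $b$, the output bits of the gadget are exactly those required by Theorem~\ref{thm:decode}.

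The circuit tries every anchor tuple $A$ and every value for $s_D$. It sets $s_A=\tau$, and obtains each remaining bit of $s_U$ as the majority of its $R$ gadgets for $A$. This gives $O(\log n)$ candidates. For each good seed, the list contains $s_U$ with probability at least $1-ne^{-R/8}$ over the construction. Averaging over the seed and applying Markov's inequality, as in the previous proof, gives Definition~\ref{def:leak}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maj}]
Here $k=\lfloor d/2\rfloor$. Fix $w=\lfloor\eps d/4\rfloor$ inputs of the majority to $1$. The expected number of ones now exceeds half the number of inputs by $w/2$. By Hoeffding's bound, the majority is $0$ with probability at most $e^{-w^2/(2d)}$, however ties are broken. For lines, $c$ depends only on $\gamma$, so this is at most $k^{-2c}/2$ when $d$ is large. Apply Lemma~\ref{lem:bias} with lines.
\end{proof}

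\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Choose $b$ with $\p[Q=b]\ge1/2$. As long as $\p[Q=b]<5/6$, fix a most influential variable to $b$. By monotonicity, this raises $\p[Q=b]$ by half the influence of the variable. By Fact~\ref{fact:kkl}, the gain is at least $(5c_0/72)(\log d)/d$. For large $d$, the process therefore stops after $w\le\eps d/4$ steps, and $Q$ is $(w,1/6)$-biasable. Apply Lemma~\ref{lem:bias} with hyperplanes and $\eta_0=1/3$.
\end{proof}

\section{From Leaks to Attacks}\label{sec:attacks}

We finish by deriving the attacks from Definition~\ref{def:leak}.

\begin{theorem}\label{thm:attacks}
Suppose that $P$, with constant noise rate $0\le\eta<1/2$, has a leaking reduction with blowup $B$. Let $H$ be as in Definition~\ref{def:leak}, with at least $\ell=\lceil\log n\rceil$ edges.
\begin{enumerate}[label=(\arabic*)]
\item Appending $O(B\log n)$ edges to $H$ gives an $(r,\alpha-\eps)$-expander on which a polynomial-size circuit distinguishes the output from uniform with advantage $1-o(1)$. The circuit reads only the new edges and the first $\ell$ edges of $H$.
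\item Appending at most $nB$ edges gives an $(r,\alpha-\eps)$-expander on which a polynomial-size circuit lists $O(\log n)$ strings that include the seed with probability $1-o(1)$. If $\eta=0$, the function can be inverted with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), let $U$ be the set of vertices in the first $\ell$ edges of $H$. Each candidate for $s_U$ predicts the output bits of these edges. Accept if some candidate makes at most $(1/4+\eta/2)\ell$ mistakes. On a true output we accept with probability $1-o(1)$, by Hoeffding's bound. On a uniform string the list is independent of these $\ell$ bits, so we accept with probability $O(\log n)\cdot e^{-\Omega(\ell)}=o(1)$.

For (2), let $U=[n]$. If $\eta=0$, evaluate the function on every candidate and return one that matches.
\end{proof}

A suitable $H$ always exists. If $H$ consists of $m\le n^{\eps\gamma d/4}$ independent uniform edges, then any $t$ edges give $dt$ draws, and the calculation~\eqref{eq:repeats} shows that $H$ is an $(r,1-\eps/2)$-expander with probability $1-o(1)$. Taking $m=n$, Theorems~\ref{thm:xor} and~\ref{thm:attacks} give $(n^{1-\gamma},1-2\eps)$-expanders with polynomially many edges on which noisy $k$-XOR is easy.

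\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\gamma=0.01$ and $\eps=0.05$, so that $\eps\gamma/4\ge10^{-4}$. Take an $(n^{0.99},0.975)$-expander $H$ with $m$ edges, and apply Theorems~\ref{thm:maj} and~\ref{thm:attacks}. The result is an $(n^{0.99},0.925)$-expander, with $o(n)$ new edges for distinguishing and $o(n^2)$ new edges for inverting. To return to exactly $m$ edges, delete the same number of edges of $H$, keeping the first $\ell$. Deleting edges preserves expansion, and it affects neither the distinguisher nor the list of candidates.
\end{proof}

\end{document}
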